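\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cV}{\mathcal V}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[A converse to the cohomological obstruction]{A converse to the cohomological obstruction for quasiregular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

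\begin{document}

\begin{abstract}
By a theorem of Heikkil\"a, a quasiregular $\omega$-curve $\R^n\to N$ of infinite energy into a closed manifold yields a graded algebra homomorphism $H^*_\dR(N)\to\bigwedge^*\R^n$ which does not annihilate a non-zero class $[\omega]$ in the K\"unneth ideal. We prove that, for simply connected $N$, every homomorphism $H^*_\dR(N)\to\bigwedge^*\R^n$ is the asymptotic pull-back of a Lipschitz map $\R^n\to N$. If also $n<\dim N$, and $N$ is formal or the class lies outside the K\"unneth ideal, then Heikkil\"a's condition characterizes the classes containing a quasiregularly elliptic form. As applications, closed quasiregularly elliptic manifolds with finite fundamental group are elliptic in the sense of Gromov, and there exist non-formal simply connected elliptic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed, connected, and oriented Riemannian manifold and let $\omega$ be a closed non-vanishing $n$-form on $N$, where $2\le n\le\dim N$. Following Pankka \cite{Pankka}, we call a continuous map $F\in W^{1,n}_{\mathrm{loc}}(\R^n,N)$ a \emph{quasiregular $\omega$-curve} if, for some $K\ge1$,
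\[
(\norm{\omega}\circ F)\norm{DF}^n\le K(\star F^*\omega)\quad\text{a.e.~in }\R^n.
\]
For $\omega=\vol_N$, these are the quasiregular maps. The pair $(N,\omega)$ is \emph{quasiregularly elliptic} if there is a non-constant curve, and \emph{infinite energy quasiregularly elliptic} if there is a curve with $\int_{\R^n}F^*\omega=\infty$.

After the dimension bounds of Bonk and Heinonen \cite{BH} and Prywes \cite{Prywes}, Heikkil\"a and Pankka \cite{HP} showed that the de Rham algebra of a closed quasiregularly elliptic $n$-manifold embeds into $\ext^*\R^n$. Let $K^n(N)\subset H^n_\dR(N)$ be the span of the products of classes of positive degree, that is, the $n$th layer of the K\"unneth ideal. Heikkil\"a \cite[Theorem 1.2]{Heikkila} extended the result to curves: \emph{If $(N,\omega)$ is infinite energy quasiregularly elliptic and $0\ne[\omega]\in K^n(N)$, then some graded algebra homomorphism $\Phi\colon H^*_\dR(N)\to\ext^*\R^n$ satisfies $\Phi[\omega]\ne0$.} Ikonen \cite[Section 1.3]{Ikonen} removed the energy assumption: \emph{If $[\omega]\in K^n(N)$, then every non-constant quasiregular $\omega$-curve $\R^n\to N$ has infinite energy.}

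There is a parallel theory for Lipschitz maps. We say that a Lipschitz map $f\colon\R^n\to N$ has \emph{positive asymptotic $c$-degree}, where $c\in H^n_\dR(N)$, if
\[
\limsup_{r\to\infty}r^{-n}\int_{B^n(0,r)}f^*\omega>0
\]
for one, and hence every, $\omega\in c$. Gromov \cite[2.41]{Gromov} calls $N$ \emph{elliptic} if such a map exists for $c=[\vol_N]$. Berdnikov, Guth, and Manin \cite[Theorem C$'$]{BGM} proved that a \emph{formal} simply connected closed $n$-manifold is elliptic if and only if its de Rham algebra embeds into $\ext^*\R^n$, and asked whether a non-formal one can be elliptic. Whether the two notions of ellipticity agree for closed manifolds is a question going back to Gromov; see Manin and Prywes \cite{MP}.

Our main result turns Heikkil\"a's necessary condition into a characterization.

\begin{theorem}\label{thm:main}
Let $N$ be a closed and simply connected Riemannian manifold, let $2\le n\le\dim N$, and let $0\ne c\in H^n_\dR(N)$. Consider the following conditions.
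\begin{enumerate}
\item $(N,\omega)$ is infinite energy quasiregularly elliptic for some non-vanishing $\omega\in c$.
\item $(N,\omega)$ is quasiregularly elliptic for some non-vanishing $\omega\in c$.
\item There is a graded algebra homomorphism $\Phi\colon H^*_\dR(N)\to\ext^*\R^n$ with $\Phi c\ne0$.
\item There is a Lipschitz map $\R^n\to N$ of positive asymptotic $c$-degree.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)\Leftrightarrow(4)$. All four conditions are equivalent if $n<\dim N$ and
\begin{equation}\label{eq:cases}
N\text{ is formal},\quad\text{or}\quad c\notin K^n(N),\quad\text{or}\quad n\le4.
\end{equation}
\end{theorem}

The new implications are $(3)\Rightarrow(4)$, with no formality assumption, and $(3)\Rightarrow(1)$. Condition (3) always holds for $c\notin K^n(N)$. Thus, for $n<\dim N$, every class outside the K\"unneth ideal contains a quasiregularly elliptic form.

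\begin{remark}
We do not prove $(3)\Rightarrow(1)$ when $n=\dim N$, or when all three conditions in \eqref{eq:cases} fail. Also, the form $\omega$ in (1) is constructed, not prescribed. Some assumption on $\pi_1(N)$ is necessary. Indeed, if $P$ is a hyperbolic rational homology $3$-sphere, then the class $[\vol_P]$ on $P\times\bS^2$ satisfies (3). It does not satisfy (4), since $\vol_P$ has a bounded primitive on the universal cover.
\end{remark}

\subsection*{Realization of homomorphisms}

We obtain $(3)\Rightarrow(4)$ from a more precise statement. For a map $f$ on $\R^n$, we write $f_r(x)=f(rx)$.

\begin{theorem}\label{thm:realization}
Let $N$ be a closed and simply connected Riemannian manifold, let $n\ge2$, and let $\Phi\colon H^*_\dR(N)\to\ext^*\R^n$ be a graded algebra homomorphism. Then there exists a Lipschitz map $f\colon\R^n\to N$ such that, for every $k$ and every closed $k$-form $\alpha$ on $N$,
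\[
r^{-k}f_r^*\alpha\rightharpoonup\Phi[\alpha]\quad\text{weakly$^*$ in $L^\infty$ as }r\to\infty.
\]
\end{theorem}

\subsection*{Examples and applications}

The first corollary answers the question of Berdnikov, Guth, and Manin. Manin and Prywes \cite[Section 1.7]{MP} single out the $7$-manifold below. They report a sketch of a construction which loses a logarithmic factor, and suspect that the manifold is not elliptic.

\begin{corollary}\label{cor:elliptic}
A closed simply connected $n$-manifold is elliptic if and only if its de Rham algebra embeds into $\ext^*\R^n$. In particular, the non-formal $7$-manifold obtained by pulling back the Hopf bundle $\bS^7\to\bS^4$ under a degree one map $\bS^2\times\bS^2\to\bS^4$ is elliptic.
\end{corollary}

The second settles one direction of Gromov's question for finite fundamental groups.

\begin{corollary}\label{cor:finite}
Let $N$ be closed with $\pi_1(N)$ finite. If $(N,\omega)$ is quasiregularly elliptic and $[\omega]\ne0$, then $N$ admits a Lipschitz map of positive asymptotic $[\omega]$-degree. In particular, if $N$ is quasiregularly elliptic, then it is elliptic.
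\end{corollary}

In the third, the product form was excluded for $\nu\ge8$ in \cite{Heikkila}.

\begin{corollary}\label{cor:product}
Let $S_\nu=\#^\nu(\bS^2\times\bS^2)$. The class of $\pi_1^*\vol_{S_\nu}\wedge\pi_2^*\omega_{\mathrm{sym}}$ on $S_\nu\times\C P^2$ contains a quasiregularly elliptic form if and only if $\nu\le3$.
\end{corollary}

\subsection*{Idea of the proof}

We say that a Lipschitz map $f\colon\R^n\to N$ has \emph{uniformly positive $c$-degree} if, for $\omega\in c$, there is a constant $C$ with
\[
\int_Qf^*\omega\ge|Q|-C|\partial Q|\quad\text{for every cube }Q\subset\R^n.
\]
The implication $(3)\Rightarrow(1)$ splits into two theorems.

\begin{theorem}\label{thm:uniform}
In the setting of Theorem~\ref{thm:main}, suppose that (3) and \eqref{eq:cases} hold. Then there exists a Lipschitz map $\R^n\to N$ of uniformly positive $c$-degree.
\end{theorem}

\begin{theorem}\label{thm:curve}
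Let $N$ be a closed, connected, and oriented Riemannian manifold, let $2\le n\le\dim N-2$, and let $c\in H^n_\dR(N)$. If there is a Lipschitz map $\R^n\to N$ of uniformly positive $c$-degree, then there exist a non-vanishing $\omega\in c$ and a Lipschitz map $F\colon\R^n\to N$ with $\star F^*\omega\ge1$ a.e.
\end{theorem}

As in \cite{BM,BGM}, Manin's shadowing principle \cite{Manin} reduces the construction of Lipschitz maps to that of bounded morphisms from a model of $N$ to forms on $\R^n$. The generators of our model have a word length $\ell$, and their natural size at scale $R$ is $R^{\ell-1}$. Since $\Phi$ is multiplicative, it extends to a morphism of size $R^{\ell-2}$ for $\ell\ge2$. The spare factor $R$ lets us confine the large terms to a hierarchy of thin walls. Inside the walls we trade these terms for oscillation, scale by scale, and lose only a small power of the scale. We pay for the loss by corrugating the domain, in the spirit of Nash and Kuiper.

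The proof of Theorem~\ref{thm:curve} combines Alexander's construction of branched covers \cite{Alexander}, a general position argument in the style of Thurston's jiggling \cite{Thurston}, and Sullivan's duality between closed forms and positive cycles \cite{Sullivan}.

\subsection*{Organization of the article}

Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} from the other three theorems. Section~\ref{sec:prelim} contains the preliminaries and the corrugation lemma, and Section~\ref{sec:scale} the passage to smaller scales. Theorems~\ref{thm:realization}, \ref{thm:uniform}, and \ref{thm:curve} are proved in Sections~\ref{sec:realization}, \ref{sec:uniform}, and \ref{sec:curve}, and the corollaries in Section~\ref{sec:examples}.

\section{Reduction of Theorem~\ref{thm:main} to Theorems~\ref{thm:realization}, \ref{thm:uniform}, and \ref{thm:curve}}\label{sec:reduction}

We write $dx=dx_1\wedge\cdots\wedge dx_n$. If (3) holds, a linear change of variables gives $\Phi c=dx$, and we assume this whenever we use (3).

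\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly $(1)\Rightarrow(2)$. For $c\in K^n(N)$, the implication $(2)\Rightarrow(3)$ follows from the theorems of Ikonen and Heikkil\"a. For $c\notin K^n(N)$, choose a linear map $H^n_\dR(N)\to\ext^n\R^n$ which annihilates $K^n(N)$ but not $c$. Its extension by the identity in degree zero and by zero in the other degrees is a homomorphism.

Theorem~\ref{thm:realization} gives $(3)\Rightarrow(4)$. For the converse, we use the argument of \cite{BGM}; see also \cite[Section 2]{MP}. Choose radii $r_i\to\infty$ realizing the upper limit. For exact $k$-forms $\alpha$, the bounded forms $r_i^{-k}f_{r_i}^*\alpha$ tend weakly$^*$ to zero. Hence, along a subsequence, they converge for all closed $\alpha$, and the limit depends only on $[\alpha]$. The limit is multiplicative, since the exterior product of bounded closed forms is weakly$^*$ continuous. Its value on $c$ has positive integral over the unit ball, so evaluation at a suitable point gives $\Phi$.

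Suppose finally that $n<\dim N$. Then $n\le\dim N-2$, because $H^{\dim N-1}_\dR(N)=0$. Under (3) and \eqref{eq:cases}, Theorems~\ref{thm:uniform} and \ref{thm:curve} give a Lipschitz map $F$ with $\star F^*\omega\ge1$. Such a map is a quasiregular $\omega$-curve of infinite energy.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:uniform}, the manifold $N$ is closed and simply connected. We write $E^t$ for the open $t$-neighborhood of a set $E\subset\R^n$.

\subsection*{Flat forms}

Let $\Omega^*_\flat(X)$ be the differential graded algebra of locally bounded measurable forms on $X$ with locally bounded weak exterior derivative. We denote the comass by $|\cdot|$, and inequalities for forms hold almost everywhere. Flat forms pull back under Lipschitz maps. If $g$ maps an open set $U$ into an open set $U'$ and $\norm{Dg}\le s$ in $U$, then $\norm{g^*\alpha}_{\infty,U}\le s^k\norm{\alpha}_{\infty,U'}$ for $k$-forms $\alpha$; see \cite[Chapters IX and X]{Whitney} and \cite[Section 2]{BM}.

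A Lipschitz homotopy $H$ has a \emph{homotopy operator} $h\alpha=\int_0^1\iota_{\partial_s}H^*\alpha\,ds$, which satisfies $dh+hd=H_1^*-H_0^*$. On $X\times[0,1]$, we denote the operator of the homotopy $(x,st)$ by $I$. Forms on $X$ are regarded also as forms on $X\times[0,1]$.

\subsection*{Models}

Let $(\mathbb L(W),\partial)$ be the real minimal Quillen model of $N$. Here $\mathbb L(W)$ is the free graded Lie algebra on the desuspended reduced homology of $N$, and $\partial$ increases word length. Its cochain algebra is a Sullivan model $\mu\colon(\ext V,d_N)\to\Omega^*(N)$ with the following properties; see \cite[Sections 22--24]{FHT}.
\begin{itemize}
\item The space $V=\bigoplus V^k_\ell$ is graded by degree $k$ and word length $\ell\ge1$. It has finite type, and $V^k_\ell=0$ unless $k>\ell$.
\item We have $d_N=d_0+\delta$, where $d_0$ is dual to the bracket and $\delta$ to $\partial$. Thus $d_0V_\ell\subset\sum_{i+j=\ell}V_iV_j$ and $\delta V_\ell\subset\bigoplus_{i<\ell}V_i$.
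\item For both $d_0$ and $d_N$, the inclusion $\R\oplus V_1\to\ext V$ induces an isomorphism onto cohomology. We identify $V_1$ with $H^{>0}_\dR(N)$ using $\mu$.
\end{itemize}
For $v\in V_2$, the exact element $d_Nv$ is a polynomial in $V_1$. Hence
\begin{equation}\label{eq:length-two}
\delta v\text{ lies in the K\"unneth ideal}\quad\text{and}\quad\Phi(d_Nv)=0\qquad\text{for }v\in V_2
\end{equation}
whenever $\Phi$ is a homomorphism on $H^*_\dR(N)$.

Let $Y$ be a boundary connected sum of thickened spheres, one for each element of a homogeneous basis of $V_1$. Pulling back bump forms from the spheres, we represent this basis by closed forms on $Y$ all of whose products vanish. This gives a minimal model
\begin{equation}\label{eq:wedge}
m_Y\colon(\ext V,d_0)\to\Omega^*(Y)\quad\text{with}\quad m_Y(V_\ell)=0\text{ for }\ell\ge2.
\end{equation}

We fix a basis $\cV$ of $\bigoplus_{k\le n}V^k$ adapted to both gradings. In all estimates, $v$ runs through $\cV$, and $k$ and $\ell$ denote its degree and length. An \emph{algebraic map on $X$} is a morphism of differential graded algebras $(\ext V,d_N)\to\Omega^*_\flat(X)$.

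\subsection*{The shadowing principle}

We use the following case of \cite[Theorem 4.1]{Manin}, applied to a triangulation of a cube at unit scale. The homotopy hypothesis in \cite{Manin} is automatic, because cubes are contractible.

\begin{theorem}[Manin]\label{thm:shadow}
Let $X$ be a compact simply connected Riemannian manifold, possibly with boundary, with a minimal model $m_X\colon\mathcal M\to\Omega^*(X)$ and fixed generators. For each $L$ there is a constant $C$ with the following property. Let $Q\subset\R^n$ be a cube of side at least $1$ and let $\phi\colon\mathcal M\to\Omega^*_\flat(Q)$ be a morphism bounded by $L$ on the generators. Then there exist a $C$-Lipschitz map $f\colon Q\to X$ and a morphism $\Psi\colon\mathcal M\to\Omega^*_\flat(Q\times[0,1])$, bounded by $C$ on the generators of degree at most $n$, with $\Psi|_{t=0}=\phi$ and $\Psi|_{t=1}=f^*m_X$.
\end{theorem}

Flat forms are treated in \cite[Section 6]{BM}. The flat case also reduces to the smooth one as follows. Extend $\phi$ to $\R^n$ by the nearest point retraction, and write $\id-S=dh+hd$ for a mollification $S$ at unit scale. Define inductively on the generators $\Psi(u)=\phi(u)+I\Psi(du)-d(t\,h\alpha)$, where $\alpha=(\phi(u)+I\Psi(du))|_{t=1}$. This is a bounded homotopy from $\phi$ to the smooth morphism $u\mapsto S\alpha+h\,d\alpha$.

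\begin{corollary}\label{cor:shadow}
Let $\phi$ be an algebraic map on a cube $Q$ of side at least $1$ with $|\phi(v)|\le L$. Then there is a $C$-Lipschitz map $f\colon Q\to N$ such that $f^*\mu(v)-\phi(v)$ has a primitive bounded by $C$ whenever $\ell=1$. The constant $C$ is independent of $Q$ and $\phi$.
\end{corollary}

\begin{proof}
Take a minimal model $\iota\colon\mathcal M\to\ext V$ and apply Theorem~\ref{thm:shadow} to $\phi\iota$ and $m_N=\mu\iota$. Choose a cocycle $z\in\mathcal M$ with $\iota z=v+d_Nu$. The primitive is $(I\Psi(z))|_{t=1}-f^*\mu(u)+\phi(u)$.
\end{proof}

\subsection*{Corrugation}

A \emph{grid of spacing $M$} is a translate of $\bigcup_i\{x_i\in M\Z\}\subset\R^n$.

\begin{lemma}\label{lem:corrugation}
There is $q=q(n)$ with the following property. Let $0<s\le1/2$, let $w>0$, and let $Z$ be a set of points at distance at most $w$ from a grid of spacing $M\ge ws^{-q}$. Then there is a smooth map $g\colon\R^n\to\R^n$ such that
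\begin{enumerate}
\item $\norm{Dg}\le1+s$ and $|g-\id|\le ws^{-q}$,
\item $g(x)=x$ if $\dist(x,Z)\ge ws^{-q}$, and
\item $\norm{Dg(x)}\le s$ if $g(x)\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $s$ by a fixed power of $s$. It therefore suffices to treat small $s$ and to obtain the bounds $1+Cs$ and $Cs$ with $C=C(n)$. We may also assume that the grid is $\bigcup_i\{x_i\in M\Z\}$.

For $0<\tau\le s$, $b>0$, and $p\ge8b/(\tau s)$, there is a smooth increasing function $\kappa\colon\R\to\R$ with $\kappa'\le1+s$, $|\kappa-\id|\le2b/\tau$, $\kappa(t+p)=\kappa(t)+p$, and $\kappa(t)=\tau t$ for $|t|\le b/\tau$. We call it a \emph{staircase with data $(\tau,b,p)$}. It has slope $\tau$ wherever its value is within $b$ of $p\Z$.

We first construct a planar map, assuming $M\ge ws^{-9}$. Choose $p\in[ws^{-5},2ws^{-5}]$ with $sM\in2p\Z$. Let $z$ be a smooth function with $|z'|\le1/s$ and $|z(x)-s^{-1}\dist(x,2p\Z)|\le w$. Let $\kappa_0$, $\kappa_+$, and $\kappa_-$ be staircases with data $(s^2,p,M)$, $(s,2w/s,2p)$, and $(s,6w/s^2,2p)$. Put
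\[
U_1=\kappa_-(x-sy)+sy,\qquad U=\kappa_+(U_1+sy)-sy,
\]
and $G(x,y)=(U,\kappa_0(y)-s^2z(U))$. Then $\norm{DG}\le1+Cs$ and $|G-\id|\le ws^{-8}$.

We claim that $\norm{DG}\le Cs$ wherever the second coordinate of $G$ is within $w$ of a point $iM\in M\Z$. There $|\kappa_0(y)-iM|\le p$, so $\kappa_0'(y)=s^2$ and $|y-iM-z(U)|\le w/s^2$. It follows that $U+sy$ or $U-sy$ is within $2w/s$ of $2p\Z$. In the first case, $\kappa_+$ has slope $s$ at $U_1+sy$. In the second case, $|U-U_1|\le4w/s^2$ shows that $\kappa_-$ has slope $s$ at $x-sy$. In both cases $|\nabla U|\le Cs$, and the claim follows.

Next, number the ordered pairs $(i,j)$ with $i\ne j$ lexicographically by $r=1,\dots,n(n-1)$. Let $G_r$ act on $(x_j,x_i)$ as the planar map with $w_r=ws^{-9(r-1)}$ in place of $w$, and fix the other coordinates. The map $\tilde g=G_1\circ\cdots\circ G_{n(n-1)}$ is $(1+Cs)$-Lipschitz and moves points by at most $\Delta=ws^{-9n(n-1)}$.

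Suppose that $\tilde g(x)$ is within $w$ of $\{x_i\in M\Z\}$. Then the output of each factor $G_r$ is within $w_r$ of this set. Hence the differential of the factor indexed by $(i,j)$ is within $Cs$ of the coordinate projection annihilating $e_i$ and $e_j$. These $n-1$ factors are consecutive and the product of the projections is zero. Thus $\norm{D\tilde g(x)}\le Cs$.

Finally, let $\chi\colon\R^n\to[0,1]$ be smooth, equal to $1$ on $Z^{2\Delta}$, supported in $Z^{4\Delta/s}$, and such that $|\nabla\chi|\le s/\Delta$. Then $g=\id+\chi(\tilde g-\id)$ has the required properties.
\end{proof}

\section{Reduction of scale}\label{sec:scale}

In this section, we show that large terms of length $\ell\ge2$ can be removed from an algebraic map at a small cost. The first lemma gains an arbitrary factor $\lambda$ in scale and loses a constant which does not depend on $\lambda$.

\begin{lemma}\label{lem:step}
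There is $C_0\ge2$ such that, for every $\lambda\ge2$, there exist $\varepsilon_0>0$ and $T\ge1$ with the following property. Let $d'=d_0+\delta'$ be a differential on $\ext V$, where $\delta'V_\ell\subset\bigoplus_{i<\ell}V_i$ and $\delta'$ has norm at most $\varepsilon_0$ on $V^k$ for $k\le n-1$. Let $E\subset\R^n$ be closed and let $\theta\colon(\ext V,d')\to\Omega^*_\flat(\R^n)$ be a morphism with
\[
|\theta(v)|\le1\text{ on }E\qquad\text{and}\qquad|\theta(v)|\le\lambda^{1-\ell}\text{ on }E^T\setminus E.
\]
Then there is a morphism $\theta'\colon(\ext V,d')\to\Omega^*_\flat(\R^n)$ which equals $\theta$ outside $E^T$ and satisfies $|\theta'(v)|\le C_0\lambda^{1-\ell}$ on $E^T$. For $\ell=1$, the form $\theta'(v)-\theta(v)$ has a primitive bounded by $T$.
\end{lemma}

\begin{proof}
Here $C$ denotes constants independent of $\lambda$, and $C_\lambda$ constants which may depend on $\lambda$. Fix a grid of spacing $M=2\lambda^q$ and let $T\ge(\sqrt n+4)M$. We call a closed cube of the grid \emph{active} if it meets $E$.

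Let $Q$ be active, and let $h$ be the homotopy operator of its radial contraction. By induction on length, define
\[
A(v)=\theta(v)+h\bigl(A(d_0v)-\theta(d'v)\bigr).
\]
The form in parentheses is closed by induction, so $dA(v)=A(d_0v)$. Thus $A$ is a morphism $(\ext V,d_0)\to\Omega^*_\flat(Q)$. Also by induction, $|A(v)-\theta(v)|\le C_\lambda\varepsilon_0$. Hence $|A(v)|\le2$ if $\varepsilon_0$ is small.

Apply Theorem~\ref{thm:shadow} to $A$ and the model \eqref{eq:wedge}. We obtain a morphism $\Psi$ on $Q\times[0,1]$ with $|\Psi(v)|\le C$, $\Psi|_{t=0}=A$, and $\Psi(v)|_{t=1}=0$ for $\ell\ge2$. Since $d_0$ is quadratic and there are no generators of degree one, we may redefine $\Psi$ to be zero on all generators of degree greater than $n$. We return to the differential $d'$ by setting, again by induction on length,
\[
\Theta(v)=\Psi(v)+\theta(v)-A(v)+I\bigl(\Theta(d'v)-\Psi(d_0v)\bigr).
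\]
The homotopy formula gives $d\Theta(v)=\Theta(d'v)$. Moreover $\Theta|_{t=0}=\theta$ and $|\Theta(v)-\Psi(v)|\le C_\lambda\varepsilon_0$. We choose $\varepsilon_0$ so that the last quantity is at most $\lambda^{-n}$.

Let $\chi\colon Q\to[0,1]$ be smooth with $|\nabla\chi|\le C$, zero near $\partial Q$, and equal to $1$ where $\dist(\cdot,\partial Q)\ge1$. Let $\psi$ be the pull-back of $\Theta$ under $x\mapsto(x,\chi(x))$ on each active cube, and let $\psi=\theta$ elsewhere. Let $Z_0$ be the set of points of active cubes at distance at most $1$ from the grid. Then
\[
|\psi(v)|\le C\text{ on }E^T\qquad\text{and}\qquad|\psi(v)|\le C\lambda^{1-\ell}\text{ on }E^T\setminus Z_0.
\]

Let $g$ be given by Lemma~\ref{lem:corrugation} with $Z=Z_0^1$, $w=2$, and $s=1/\lambda$, and put $\theta'=g^*\psi$. The map $g$ is the identity outside $E^T$, and the segment from $x\in E^T$ to $g(x)$ stays in $E^T$. On $g^{-1}(Z)$ we have $|\theta'(v)|\le C\lambda^{-k}\le C\lambda^{1-\ell}$. On $g^{-1}(E^T\setminus Z_0)$ we have $|\theta'(v)|\le2^nC\lambda^{1-\ell}$. These open sets cover $E^T$, which gives $C_0$.

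For $\ell=1$, the forms $\Theta(v)$ and $\psi(v)$ are closed. The homotopy $(x,s\chi(x))$ and the linear homotopy from $\id$ to $g$ then give a primitive of $\theta'(v)-\theta(v)$ bounded by $CM$. It remains to take $T\ge CM$.
\end{proof}

We say that an algebraic map $\phi$ has \emph{size $(a,\rho)$} on a set if
\[
|\phi(v)|\le a^{k-1}\rho^{\ell-1}
\]
there. For $0<a\le1\le\rho$, put
\begin{equation}\label{eq:normalize}
\theta(v)=a^{1-k}\rho^{1-k-\ell}(\rho\cdot\id)^*\phi(v).
\end{equation}
Then size $(a,\rho)$ corresponds to $|\theta(v)|\le1$, and size $(a,\rho/\lambda)$ to $|\theta(v)|\le\lambda^{1-\ell}$. Comparing exponents, we see that $\theta$ is a morphism for $d_0+\delta'$, where $\delta'$ is obtained by multiplying each component $V_\ell\to V_{\ell-i}$ of $\delta$ by $a\rho^{1-i}\le a$. Thus there is $a_0=a_0(\lambda)\in(0,1]$ such that Lemma~\ref{lem:step} applies whenever $a\le a_0$. Since $k\ge2$, its output has size $(C_0a,\rho/\lambda)$.

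\begin{proposition}\label{prop:descent}
Let $\sigma>0$ and $L\ge1$. There exist constants $C$ and $\lambda$, depending only on $N$, $n$, $\sigma$, and $L$, with the following property. Let $\varrho\colon\R^n\to[1,\infty)$ be bounded and $1$-Lipschitz, and let $\phi$ be an algebraic map on $\R^n$ with
\begin{equation}\label{eq:rho}
|\phi(v)|\le L\varrho^{\ell-1-\sigma k}.
\end{equation}
Then there is an algebraic map $\phi'$ on $\R^n$ with $|\phi'(v)|\le C$. For $\ell=1$, the form $\phi'(v)-\phi(v)$ is a finite sum $\sum_{m\ge1}d\gamma_m$, where $|\gamma_m|\le C\lambda^m$ and $|d\gamma_m|\le C2^{-m}$.
\end{proposition}

\begin{proof}
Choose $\lambda\ge2$ with $\lambda^\sigma\ge C_0$, and put $\rho_m=\lambda^m$ and $a_m=a_0C_0^{-m}$. After a dilation of $\R^n$ by a fixed factor, we may assume that $\varrho$ is $1/(2T)$-Lipschitz and that $L$ is as small as we wish in terms of $\lambda$, $a_0$, and $C_0$.

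Let $E_m=\{\varrho\ge\rho_m\}$. Then $E_0=\R^n$, the sets $E_m$ are empty for large $m$, and $E_m^{T\rho_m}\subset E_{m-1}$. On $E_{m-1}\setminus E_m$ we have
\[
|\phi(v)|\le L\rho_m^{\ell-1}C_0^{-(m-1)k}\le a_m^{k-1}\rho_{m-1}^{\ell-1},
\]
so $\phi$ has size $(a_m,\rho_{m-1})$ there.

We construct algebraic maps $\phi_m$ which have size $(a_m,\rho_m)$ on $E_m$ and equal $\phi$ outside $E_m$. For large $m$, take $\phi_m=\phi$. Given $\phi_m$, apply Lemma~\ref{lem:step} to its normalization \eqref{eq:normalize} with $a=a_m$, $\rho=\rho_m$, and $E=\rho_m^{-1}E_m$. The result is $\phi_{m-1}$, and we put $\phi'=\phi_0$. For $\ell=1$ we have $\phi_{m-1}(v)-\phi_m(v)=d\gamma_m$ with $|\gamma_m|\le T\rho_m$. This form vanishes outside $E_{m-1}$, and on $E_{m-1}$ both of its terms are bounded by $a_{m-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:realization}}\label{sec:realization}

We first extend $\Phi$ to an algebraic map which satisfies \eqref{eq:rho} with an unbounded function $\varrho$.

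\begin{proposition}\label{prop:walls}
There exist $\sigma>0$, $L\ge1$, a $1$-Lipschitz function $\varrho\colon\R^n\to[1,\infty)$, and a smooth algebraic map $\phi$ on $\R^n$ satisfying \eqref{eq:rho}. Moreover, $\phi(v)=g^*\Phi(v)$ for $v\in V_1$, where $g\colon\R^n\to\R^n$ is $2$-Lipschitz and $g(x)=x+o(|x|)$ as $|x|\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: Centered extensions.}
For $p\in\R^n$, let $h_p$ be the homotopy operator of the radial contraction to $p$. Define a smooth algebraic map $\psi_p$ by $\psi_p=\Phi$ on $V_1$ and $\psi_p(v)=h_p\psi_p(d_Nv)$ for $\ell\ge2$. By \eqref{eq:length-two}, $\psi_p$ vanishes on $V_2$. On a cube $P\ni p$ of side $R\ge1$, the operator $h_p$ has norm at most $CR$. Induction on length therefore gives
\begin{equation}\label{eq:fresh}
|\psi_p(v)|\le CR^{\ell-2}\quad\text{on $P$ for }\ell\ge2.
\end{equation}

Given $p,p'\in P$, let $p(t)$, $t\in[0,R]$, be the linear path from $p$ to $p'$. Run the same recursion on $P\times[0,R]$ with the homotopy $(p(t)+s(x-p(t)),t)$. This homotopy contracts onto a curve, on which forms of degree at least two vanish. We thus obtain an algebraic map $\psi_{p,p'}$ which equals $\Phi$ on $V_1$, satisfies \eqref{eq:fresh}, and restricts to $\psi_p$ and $\psi_{p'}$ at the two ends.

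\emph{Step 2: Walls.}
Let $\eta=1/(6n)$, and choose powers $R_0<R_1<\cdots$ of $3$ with $R_0$ large and $R_j^{1+\eta}\le R_{j+1}\le3R_j^{1+\eta}$. The \emph{cubes of level $j$} have side $R_j$ and centers in $R_j\Z^n$. They are nested, and their boundaries form a grid $\Gamma_j$. For $j\ge1$, the \emph{core} of a cube of level $j$ is the union of the cubes of level $j-1$ in its interior. The rest of the cube is its \emph{collar}, which has thickness $R_{j-1}$.

For each cube $P$ of level at least $1$, with center $p$, we define an algebraic map $\psi^P$ on the core of $P$ which equals $\psi_p$ near the boundary of the core. On level $1$, let $\psi^P=\psi_p$. Let $P$ have level $j+1$, and let $Q$ be a cube of level $j$ in its core, with center $p'$. On the core of $Q$, let $\psi^P=\psi^Q$. On the collar of $Q$, let $\psi^P$ be the pull-back of $\psi_{p,p'}$ under $x\mapsto(x,\chi(x))$. Here $\chi\colon Q\to[0,R_{j+1}]$ is smooth, zero near $\partial Q$, equal to $R_{j+1}$ near the core, and $|\nabla\chi|\le CR_{j+1}/R_{j-1}$. Since $R_{j+1}\le CR_{j-1}^{1+3\eta}$ and $\ell-2+k\le2n$, we have on this collar, for $\ell\ge2$,
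\[
|\psi^P(v)|\le CR_{j+1}^{\ell-2}(R_{j+1}/R_{j-1})^k\le CR_{j-1}^{\ell-1}.
\]

The maps $\psi^P$ of the cubes centered at the origin extend one another. They define a smooth algebraic map $\psi$ on $\R^n$ which equals $\Phi$ on $V_1$. Let $Z_j$ be the closed $R_{j-1}$-neighborhood of $\Gamma_j$. At each point $y$, either $|\psi(v)|\le C$ for all $v$, or there is $j\ge1$ such that
\begin{equation}\label{eq:wall-bound}
y\in Z_j\quad\text{and}\quad|\psi(v)(y)|\le CR_{j-1}^{\ell-1}\text{ for all }v.
\end{equation}

\emph{Step 3: Corrugation.}
Let $\sigma=\eta/(2q)$, $s_j=R_{j-1}^{-\sigma}$, and $\Delta_j=3R_{j-1}^{1+\eta/2}$. For large $R_0$, we have $s_j\le1/2$, $\prod_j(1+s_j)\le2$, and $\sum_{i\le j}\Delta_i\le R_j/8$. Let $g_j$ be given by Lemma~\ref{lem:corrugation} with $w=3R_{j-1}$, $Z=\Gamma_j^w$, and $s=s_j$. It moves points by at most $\Delta_j$ and is the identity on $B^n(0,R_j/4)$. Hence the composition $g=g_1\circ g_2\circ\cdots$ is locally finite, smooth, and $2$-Lipschitz. Since $\sum_{i\le j}\Delta_i=o(R_j)$, we also have $g(x)=x+o(|x|)$.

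Put $\phi=g^*\psi$ and
\[
\varrho(x)=\max\Bigl\{1,\ \sup_{j\ge1}\bigl(\tfrac12R_{j-1}-\dist(x,g^{-1}Z_j)\bigr)\Bigr\}.
\]
Only finitely many terms are positive on a bounded set, so $\varrho$ is finite and $1$-Lipschitz. By \eqref{eq:wall-bound}, $|\psi(v)(g(x))|\le C\varrho(x)^{\ell-1}$.

It remains to show that $\norm{Dg}\le2\varrho^{-\sigma}$. Suppose that $\varrho(x)>1$ and that $j$ realizes the supremum. Then $\varrho(x)\le R_{j-1}$, and $g(x)$ is within $2R_{j-1}$ of $\Gamma_j$. The map $g_1\circ\cdots\circ g_{j-1}$ moves points by at most $R_{j-1}/8$, so $g_j\circ g_{j+1}\circ\cdots$ maps $x$ into $\Gamma_j^{3R_{j-1}}$. Hence $\norm{Dg(x)}\le2s_j\le2\varrho(x)^{-\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Let $\phi$, $\varrho$, and $g$ be as in Proposition~\ref{prop:walls}. Let $\tau_J$ be the nearest point retraction onto $Q_J=[-J,J]^n$. Apply Proposition~\ref{prop:descent} to $\tau_J^*\phi$ and $\varrho\circ\tau_J$, and then apply Corollary~\ref{cor:shadow}. We obtain $C$-Lipschitz maps $f^J\colon Q_J\to N$ such that, for $\ell=1$,
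\[
(f^J)^*\mu(v)-g^*\Phi(v)=\sum_{m\ge0}d\gamma_m,\qquad|\gamma_m|\le C\lambda^m,\quad|d\gamma_m|\le C2^{-m}.
\]
The constants do not depend on $J$. A subsequence of $(f^J)$ converges locally uniformly to a Lipschitz map $f\colon\R^n\to N$, and the pull-backs of smooth forms converge weakly$^*$.

Let $\xi$ be a smooth compactly supported $(n-k)$-form. We estimate each term $d\gamma_m$ either directly or after integration by parts, and let $J\to\infty$. This gives
\[
\Bigl|\int_{\R^n}\xi\wedge\bigl(r^{-k}f_r^*\mu(v)-(g_r/r)^*\Phi(v)\bigr)\Bigr|\le C_\xi\sum_{m\ge0}\min\{\lambda^m/r,2^{-m}\},
\]
and the right-hand side tends to zero as $r\to\infty$. The $2$-Lipschitz maps $g_r/r$ converge locally uniformly to the identity, so $(g_r/r)^*\Phi(v)\rightharpoonup\Phi(v)$. This proves the claim for $\alpha=\mu(v)$. For an exact form $\alpha=d\beta$, the claim follows from $|r^{-k}f_r^*\beta|\le C/r$.
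\end{proof}

\section{Proof of Theorem~\ref{thm:uniform}}\label{sec:uniform}

It suffices to find algebraic maps $\phi$ on the cubes $Q_J=[-J,J]^n$ with $\phi(c)=dx$ and with bounds independent of $J$. Indeed, Corollary~\ref{cor:shadow} then gives uniformly Lipschitz maps $f^J$ with $\int_Q(f^J)^*\mu(c)\ge|Q|-C|\partial Q|$ for all cubes $Q\subset Q_J$. This inequality passes to a locally uniform limit.

If $N$ is formal, there is a morphism $(\ext V,d_N)\to(H^*_\dR(N),0)$ inducing the identity. As in \cite{BGM}, its composition with $\Phi$ is an algebraic map with constant coefficients. If $n\le4$, let $\phi=\Phi$ on $V_1$ and $\phi=0$ on $V_\ell$ for $\ell\ge2$. This is an algebraic map by \eqref{eq:length-two}, since $d_Nv$ has degree at least $5$ for $\ell\ge3$.

Suppose now that $c\notin K^n(N)$. Choose $\cV$ so that $c\in\cV$ and the other basis elements of $V^n_1$ span a space containing $K^n(N)$. For $v\in\cV$ of degree $n-1$, let $b_v$ be the coefficient of $c$ in $\delta v$. By \eqref{eq:length-two}, $b_v=0$ unless $\ell\ge3$.

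Given an algebraic map $\phi$ on $\R^n$ and a flat $(n-1)$-form $\gamma$, we may add $d\gamma$ to $\phi(c)$ and $b_v\gamma$ to each such $\phi(v)$. The result is again an algebraic map. Indeed, $\delta^2=0$ on $V$, and any product involving a modified generator has degree greater than $n$. We call this operation \emph{adding $\gamma$}.

Let $\lambda=(2C_0)^n$, $\rho_m=\lambda^m$, and $a_m=a_0(2C_0)^{-m}$, so that $a_m^{n-2}\rho_m\to\infty$. Let $\chi$ be the characteristic function of $\{|x_1|\le J\}$. We call an algebraic map on $\R^n$ \emph{$m$-admissible} if $\phi(c)=\chi\,dx$ and $|\phi(v)|\le a_m^{k-1}\rho_m^{\ell-1}$ for $v\ne c$. Adding a bounded primitive of $\chi\,dx$ to the trivial algebraic map, we obtain an $m$-admissible map for all large $m$. It remains to show that, for $m>m_0$, an $m$-admissible map yields an $(m-1)$-admissible one, where $m_0$ does not depend on $J$.

Normalize $\phi$ by \eqref{eq:normalize} with $a=a_m$ and $\rho=\rho_m$, except that $\theta(c)=\rho^{-n}(\rho\cdot\id)^*\phi(c)$. This change comes from the automorphism of $\mathbb L(W)$ which rescales the generator dual to $c$, so it preserves $d_0$ and fixes the other elements of $\cV$. In the resulting $\delta'$, the coefficient $b_v$ is multiplied by $a_m^{2-n}\rho_m^{2-\ell}\le a_m^{2-n}\rho_m^{-1}$. Hence Lemma~\ref{lem:step} applies with $E=\R^n$ when $m$ is large. It gives an algebraic map $\phi'$ with
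\[
|\phi'(v)|\le\tfrac12a_{m-1}^{k-1}\rho_{m-1}^{\ell-1}\ \text{ for }v\ne c,\qquad\phi'(c)=\chi\,dx+d\gamma,\qquad|\gamma|\le T\rho_m.
\]
For large $m$, we have $|b_v|T\rho_m\le\frac12a_{m-1}^{n-2}\rho_{m-1}^2$. Thus adding $-\gamma$ to $\phi'$ gives an $(m-1)$-admissible map. \qed

\section{Proof of Theorem~\ref{thm:curve}}\label{sec:curve}

Let $m=\dim N$, let $\omega_0\in c$, and let $f$ have uniformly positive $c$-degree. We factor $f$ through a finite complex, deform the map on the complex, and then choose the form.

\subsection*{A finite complex}

Fix a smooth triangulation of $N$, and triangulate $\R^n$ by the barycentric subdivision of a fine cubical lattice. Simplicial approximation changes $\int_Qf^*\omega_0$ by at most $C|\partial Q|$. After rescaling, we may therefore assume that $f$ is simplicial for a $\Z^n$-periodic triangulation and that
\[
\int_Qf^*\omega_0>0\quad\text{for every cube $Q$ of the unit lattice.}
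\]
Each such $Q$ is a subcomplex, and each simplex of $Q$ not contained in $\partial Q$ has a vertex in the interior of $Q$.

Label each vertex $x$ by its class modulo $3\Z^n$ and by $f(x)$. If $x$ is interior to a unit cube $Q$, include in the label also the map $f|_Q$, translated to $[0,1]^n$. The label sets of the simplices form a finite complex $B$, and $f=u\circ\beta$ for simplicial maps $\beta\colon\R^n\to B$ and $u\colon B\to N$. The map $\beta$ is injective on each $Q$. The projection $B\to\R^n/3\Z^n$ orients the $n$-simplices of $B$, and $\beta$ preserves these orientations.

Two cubes $\beta(Q)$ either coincide or meet only along their boundaries. Hence every $n$-cycle of $B$ is a linear combination of these cubes. In particular,
\begin{equation}\label{eq:cycles}
\langle u^*c,z\rangle>0\quad\text{for every $n$-cycle $z\ne0$ with non-negative coefficients.}
\end{equation}
This remains true for subdivisions of $B$.

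\subsection*{Positive tangent planes}

Let $G\colon B\to N$ be smooth on each closed simplex. A \emph{tangent $n$-vector at $b\in B$} is the image under $DG_b$ of the positive unit $n$-vector of an $n$-simplex containing $b$.

\begin{lemma}\label{lem:acute}
After a subdivision of $B$, there is a map $G\colon B\to N$, smooth on each closed simplex and homotopic to $u$, with the following properties.
\begin{enumerate}
\item $G$ is an immersion on each closed simplex.
\item The set of points $b$ with $G^{-1}(G(b))\ne\{b\}$ has zero $\mathcal H^{n-1}$-measure.
\item Some smooth $n$-form on $N$ is positive on all tangent $n$-vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $N$ in $\R^p$, and let $\pi$ be the nearest point retraction of a tubular neighborhood. The bundle $u^*\ext^{n+1}T^*N$ has rank $\binom m{n+1}>n$, so it has a continuous unit section $\Theta$. Using the orthogonal projection onto $T_{u(b)}N$, we regard $\Theta_b$ as an $(n+1)$-covector on $\R^p$.

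Take an edgewise subdivision \cite{EG} of $B$ with mesh comparable to $h$. The shapes of its simplices and the number of simplices at a vertex are bounded independently of $h$. Order the vertices, and choose vectors $s_x$ in the unit ball of $\R^p$, one vertex $x$ at a time, so that
\[
|\iota_{s_{x_i}}\cdots\iota_{s_{x_0}}\Theta_b|\ge\varepsilon^{i+1},\qquad i=0,\dots,n,
\]
for each $n$-simplex with barycenter $b$ and vertices $x_0<\dots<x_n$. Each simplex at the new vertex excludes only a subset of a slab of width $C\varepsilon$. The choice is therefore possible with $\varepsilon>0$ independent of $h$.

Now list the vertices of each $n$-simplex in positive order. If $\Theta_b(s_{x_0},\dots,s_{x_n})<0$, subdivide the simplex at its barycenter $b$ and put $s_b=-\sum_is_{x_i}$. Replacing any $s_{x_i}$ by $s_b$ reverses the sign, so the value is now at least $\varepsilon^{n+1}$ on every $n$-simplex. Extend $s$ linearly over the simplices. In positive orthonormal coordinates on an $n$-simplex, and for small $h$, we have $|s|+h|Ds|\le C$ and
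\[
\Theta_b(s,h\partial_1s,\dots,h\partial_ns)\ge1/C\quad\text{at every point }b.
\]

Put $G=\pi\circ(u+h^{1/2}s)$. Then $h^{1/2}\partial_iG$ differs by $O(h^{1/2})$ from the projection of $h\partial_is$ onto $T_{u(b)}N$. Hence, for small $h$,
\begin{equation}\label{eq:local}
\iota_{s(b)}\Theta_b\text{ is positive on all tangent $n$-vectors at $b$, for each }b\in B.
\end{equation}
This implies (1), and it persists under perturbations which are $C^1$-small on each simplex.

We next replace $G$ by $\pi\circ(G+P)$, where $P$ is a small generic $\R^p$-valued polynomial of degree at most $m$ on a Euclidean space containing $B$. Such polynomials take arbitrary values at $m+1$ distinct points. By parametric transversality, the following then holds for $r\le m+1$. If distinct points $b_1,\dots,b_r$, lying in open simplices $\tau_1,\dots,\tau_r$, have the same image $y$, then the annihilators $N_i\subset T^*_yN$ of the spaces $DG(T_{b_i}\tau_i)$ are linearly independent. Thus each point has at most $m$ preimages. The multiple points form a countable union of images of manifolds of dimension at most $2n-m\le n-2$, which gives (2).

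Identify $\ext^nT_yN$ with $\ext^{m-n}T_y^*N$ by the volume form. The tangent $n$-vectors at $b_i$ then lie in $\ext^{m-n}N_i$, and these subspaces are linearly independent. By \eqref{eq:local}, a single covector at $y$ is positive on the tangent $n$-vectors at all preimages of $y$. Compactness and a partition of unity give (3).
\end{proof}

\subsection*{Choice of the form}

Let $X$ be the disjoint union of the closed $n$-simplices of $B$. Each $n$-form $\alpha$ on $N$ defines a continuous function $\star G^*\alpha$ on $X$. We claim that this function is positive for some $\omega\in c$.

Otherwise, the Hahn--Banach theorem gives a probability measure $\nu$ on $X$ such that the current $S(\alpha)=\int_X\star G^*\alpha\,d\nu$ annihilates exact forms and satisfies $S(\omega_0)\le0$. The current $S$ is normal, and $S\ne0$ by Lemma~\ref{lem:acute}(3).

Let $\Sigma\subset B$ be the union of the $(n-1)$-skeleton and the set of multiple points. It is closed, because $G$ is locally injective in each open $n$-simplex. For each $n$-simplex $\tau$, the set $\tau\setminus\Sigma$ is connected by Lemma~\ref{lem:acute}(2). The map $G$ embeds these sets as disjoint closed submanifolds of $N\setminus G(\Sigma)$. Since $\partial S=0$, the measure $\nu$ on $\tau\setminus\Sigma$ is a constant multiple $t_\tau\ge0$ of Lebesgue measure.

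Let $z=\sum_\tau t_\tau\tau$. The normal $n$-current $S-G_\#z$ is supported in the $\mathcal H^n$-null set $G(\Sigma)$, so it vanishes by \cite[4.1.20]{Federer}. Thus $z\ne0$ and $G_\#\partial z=0$. By Lemma~\ref{lem:acute}(1) and (2), this implies $\partial z=0$. Now \eqref{eq:cycles} gives $S(\omega_0)=\langle u^*c,z\rangle>0$, a contradiction. The claim follows.

Positivity on $X$ is an open condition. The values of exact forms span every fiber of $\ext^nT^*N$, so we can add a small exact form to make $\omega$ transverse to the zero section. Since $\binom mn>m$ for $2\le n\le m-2$, the form $\omega$ is then non-vanishing. The map $F=G\circ\beta$ is Lipschitz and $\star F^*\omega$ is bounded below by a positive constant. A dilation of $\R^n$ completes the proof. \qed

\section{Examples and applications}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:elliptic}]
By Poincar\'e duality, a graded homomorphism is injective exactly when it is non-zero on the fundamental class. The first claim is therefore the equivalence of (3) and (4) in Theorem~\ref{thm:main}.

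The $7$-manifold is simply connected and non-formal; see \cite[Section 1.7]{MP}. By the Gysin sequence, its cohomology has a basis $1,a,b,a',b',[\vol]$ in degrees $0,2,2,5,5,7$. We may choose it so that the only non-zero products in positive degrees are $aa'=bb'=[\vol]$. An embedding into $\ext^*\R^7$ is given by
\[
a\mapsto dx_{12},\qquad b\mapsto dx_{13},\qquad a'\mapsto dx_{34567},\qquad b'\mapsto-dx_{24567}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The universal cover of $N$ is closed, and the lift of $[\omega]$ is non-zero. Lift the curve, apply $(2)\Rightarrow(4)$ of Theorem~\ref{thm:main}, and project back to $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
The manifold is simply connected and formal, so we only need to test condition (3), with $n=6$. If $\Phi$ exists, then $\Phi[\pi_1^*\vol_{S_\nu}]$ is non-zero on some $4$-plane. Restriction to this plane embeds $H^*_\dR(S_\nu)$ into $\ext^*\R^4$, and hence $2\nu\le6$. Conversely, such an embedding exists for $\nu\le3$, since the exterior product on $\ext^2\R^4$ has signature $(3,3)$. We extend it by $[\pi_2^*\omega_{\mathrm{sym}}]\mapsto dx_{56}$.
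\end{proof}

\end{document}
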